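\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\eps}{\epsilon}
\newcommand{\dimH}{\dim_{\mathcal H}}
\newcommand{\dimP}{\dim_{\mathcal P}}
\newcommand{\vol}{\operatorname{vol}}
\title[Non-conformal multifractal analysis]{Multifractal analysis for non-conformal toral endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study Gibbs measures for totally irreducible expanding endomorphisms and Anosov automorphisms of tori of any dimension. For every H\"older potential we find the $L^q$-spectrum for all real $q$, and we prove the multifractal formalism on a range of $q$ containing a neighbourhood of $[0,1]$. Under an explicit bound on the potential we obtain the whole spectrum of local dimensions. The main step is a sharp lower bound for the partition function on every strong unstable leaf.
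\end{abstract}
\maketitle

\section{Introduction}

For a Gibbs measure on a conformal repeller or a surface horseshoe, the mass of a small ball can be read from the orbit of its centre. The spectrum of local dimensions then follows from thermodynamic formalism, see \cite{PW,pesin}. When there are several rates of expansion, a ball is crossed by exponentially many thin dynamical boxes, and its mass depends on all of them.

Two ways around this difficulty have been found. On Bedford--McMullen carpets and sponges the boxes line up in rows. This was exploited by King \cite{king}, Olsen \cite{olsen} and Barral and Mensi \cite{BM}, and Jordan and Rams \cite{JR} removed the separation assumptions for Bernoulli measures in the plane. For self-affine measures with no such alignment, Falconer \cite{falconer} and Barral and Feng \cite{BF} obtained parts of the spectra for almost all translations. Batsis, K\"aenm\"aki and Kempton \cite{BKK} gave deterministic planar results under hypotheses on projections. These results for non-aligned systems concern positive moments and the increasing part of the spectrum. The decreasing part requires lower bounds on the mass of balls. The recent progress on the dimension of overlapping and self-affine measures \cite{hochman,shmerkin,JRap,rapaport,LPZ} does not supply such bounds at every point.

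Carpets come from diagonal integer matrices acting on a torus. Here we treat the opposite case, in which the matrix and its powers have no rational invariant subspaces. The strong unstable leaves are then dense, and there are no rows to count. We allow any dimension, complex eigenvalues, and both expanding and invertible maps. Nothing is chosen at random and nothing is assumed about projections. To our knowledge these are the first non-conformal hyperbolic maps without a product or skew product structure for which the whole $L^q$-spectrum of every Gibbs measure is known. The same applies to the whole local dimension spectrum, which we obtain for an explicit set of potentials with non-empty interior.

\section{Statement of results}

Let $X=\R^d/\Z^d$, with Lebesgue measure $\lambda$. Let $A$ be an integer matrix which is either expanding, or hyperbolic with determinant $\pm1$. We assume that $A$ is \emph{totally irreducible}: for each $k\geq1$ the characteristic polynomial of $A^k$ is irreducible over $\mathbb Q$. In particular the eigenvalues are simple, and no ratio of two of them is a root of unity. An irreducible matrix whose eigenvalues have distinct moduli is totally irreducible.

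Write $\R^d=U\oplus S$ for the unstable and stable spaces. Split $U=U_1\oplus\dots\oplus U_s$ according to the Lyapunov exponents $\chi_1>\dots>\chi_s>0$, and put
$$W_i=U_1\oplus\dots\oplus U_i,\qquad c_i=\sum_{j\leq i}\chi_j\dim U_j,\qquad \ell_i=\frac1{\chi_{i+1}}-\frac1{\chi_i},$$
with $c_0=0$ and $\ell_0=1/\chi_1$. The topological entropy is $h_A=c_s$. In the invertible case a superscript $-$ marks the same objects for $A^{-1}$. In the expanding case all such terms are to be omitted. A sum over $(c,\ell)$ runs over the pairs $(c_i,\ell_i)$, $0\leq i<s$, and $(c_i^-,\ell_i^-)$, $0\leq i<s^-$. We set
$$K^+(x)=\sum_{i<s}\ell_i\max\{x-c_i,0\},\qquad K=K^++K^-,\qquad \ell_*=\ell_0+\ell_0^-.$$
Thus $d-K(h_A-h)$ is the Lyapunov dimension of a measure of entropy $h$.

Let $\mu\neq\lambda$ be the equilibrium state of a H\"older function $\phi:X\to\R$. With $P$ denoting pressure, let
$$\psi=\phi-P(\phi)+h_A,\qquad T(q)=P(q\psi)-h_A.$$
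The function $T$ is analytic and strictly convex, and $T(0)=T(1)=0$. Let $\mu_q$ be the equilibrium state of $q\psi$, and put
$$a_q=T'(q)=\int\psi\,d\mu_q,\qquad I_q=qa_q-T(q)=h_A-h(\mu_q).$$
The numbers $a_q$ fill an interval $(a_{\min},a_{\max})$. On its closure $T^*(a)=\sup_q(qa-T(q))$ is continuous, and $T^*(a_q)=I_q$.

For $c>0$ we define a threshold $q_c$ and a slope $p_c\leq0$.
\begin{itemize}
\item If $c\leq I_1$, then $q_c\in(0,1]$ solves $I_{q_c}=c$, and $p_c=a_{q_c}-c$.
\item If $c>I_1$, then $p_c=0$ and $q_c$ is the solution $q>1$ of $T(q)=(q-1)c$. When $c\geq a_{\max}$ there is no solution and we put $q_c=\infty$.
\end{itemize}
We also put $q_0=-\infty$. Note that $q_c$ is non-decreasing in $c$. Finally let
$$T_c(q)=\begin{cases}qp_c&\text{if }q<q_c,\\ T(q)-(q-1)c&\text{if }q\geq q_c.\end{cases}$$

Let $\Sigma_r(q)$ be the supremum of $\sum_j\mu(B(x_j,r))^q$ over families of disjoint balls of radius $r$, and let
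$$X_\alpha=\Big\{x\in X:\lim_{r\to0}\frac{\log\mu(B(x,r))}{\log r}=\alpha\Big\}.$$
The first two theorems hold for every H\"older potential.

\begin{theorem}\label{lq}
For every $q\in\R$ the limit of $\log\Sigma_r(q)/\log r$ as $r\to0$ exists and equals
$$\tau(q)=d(q-1)-\sum_{(c,\ell)}\ell\,T_c(q).$$
\end{theorem}

So $\tau$ fails to be analytic exactly at the finite thresholds $q_c$, and it has a corner at those with $q_c>1$. For $q>1$ the formula reads
\begin{equation}\label{renyi}
\frac{\tau(q)}{q-1}=d-K\Big(\frac{T(q)}{q-1}\Big),
\end{equation}
which has the form found in \cite{falconer} for typical self-affine measures and $1<q\leq2$. Tangent lines like those in $T_c$ appear for overlapping self-similar measures in \cite{BF2}.

\begin{theorem}\label{formalism}
Suppose that $I_q\leq c$ for each pair $(c,\ell)$ with $q<q_c$. Let $\alpha$ be the right derivative of $\tau$ at $q$. Then $\mu_q(X_\alpha)=1$ and
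$$\dimH X_\alpha=\dimP X_\alpha=q\alpha-\tau(q)=d-K(I_q).$$
\end{theorem}

The hypothesis always holds on an open interval containing $[0,1]$. It also holds for every $q<0$ such that $I_q$ does not exceed the least positive $c$.

For the complete spectrum, write $\psi_n=\sum_{j=0}^{n-1}\psi\circ A^j$.

\begin{theorem}\label{full}
Suppose that $a_{\max}\leq c$ for each pair $(c,\ell)$ with $c>0$. Then, uniformly in $x\in X$,
\begin{equation}\label{pointwise}
\log\mu(B(x,e^{-t}))=-dt+\psi_{[\ell_0t]}(x)+\psi^-_{[\ell_0^-t]}(x)+o(t).
\end{equation}
The set $X_\alpha$ is empty unless $d-\ell_*a_{\max}\leq\alpha\leq d-\ell_*a_{\min}$. For $\alpha$ in the interior of this interval the following hold.
\begin{enumerate}
\item If $A$ is expanding, then
$$\dimH X_\alpha=\dimP X_\alpha=d-K\big(T^*(\chi_1(d-\alpha))\big).$$
\item If $A$ is invertible, then
$$\dimH X_\alpha=d-\min\big\{K^+(T^*(a))+K^-(T^*(a^-))\big\},$$
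where the minimum is over $a,a^-\in[a_{\min},a_{\max}]$ with $\ell_0a+\ell_0^-a^-=d-\alpha$.
\end{enumerate}
\end{theorem}

Since $a_{\max}\leq\max\phi-\min\phi$, Theorem \ref{full} applies whenever the oscillation of $\phi$ is at most $\min\{\chi_1,\chi_1^-\}$. Its hypothesis is necessary for \eqref{pointwise}. Indeed \eqref{pointwise} gives $\tau(q)=d(q-1)-\ell_*T(q)$, and by Theorem \ref{lq} this forces $q_c=\infty$ for each positive $c$.

As an example take $A=\left(\begin{smallmatrix}3&1\\1&4\end{smallmatrix}\right)$ and the Riesz product
$$\mu=\prod_{j\geq0}\big(1+b\cos2\pi(A^jx)_1\big),\qquad 0<b<1.$$
Here $\psi=\log(1+b\cos2\pi x_1)<\log2<\chi_1$, so Theorem \ref{full} applies for every $b$. The function $\tau$ is analytic. Nevertheless the spectrum has a corner where it takes the value $1$, and below that value it is strictly smaller than the Legendre transform of $\tau$.

When the hypothesis of Theorem \ref{full} fails, we do not determine $\dimH X_\alpha$ outside the range of Theorem \ref{formalism}.

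In Section \ref{leaf} we deduce the three theorems from an upper and a lower bound for integrals over strong unstable leaves. Section \ref{coding} contains an entropy formula needed for both. The upper bound is proved in Section \ref{ub} and the lower bound in Section \ref{lb}.

\section{Leaf integrals and the spectra}\label{leaf}

We use an inner product in which the Lyapunov spaces are orthogonal and $A$ is a similarity on each of them. This does not affect the statements. For a subspace $E$, the closed ball of radius $\rho$ in $E$ is $E(\rho)$. Components of a vector are written $z^U$, $z^S$ and so on. The signs $\lesssim$ and $\asymp$ hide constants which do not depend on points or times. Let
$$B_{n,m}=\{z:|A^nz^U|<1,\ |A^{-m}z^S|<1\},\qquad B_n=B_{n,0}.$$
We use two standard facts \cite{bowen,PU}. The first is bounded distortion: $|\psi_n(x+z)-\psi_n(x)|\leq C_\rho$ for $z\in\rho B_n$. The second is the Gibbs property
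\begin{equation}\label{gibbs}
\mu(x+B_{n,m})\asymp\vol(B_{n,m})\,e^{\psi_n(x)+\psi^-_m(x)}.
\end{equation}
This holds for $\mu_q$ with $q\psi-T(q)$ in place of $\psi$. Integrating over $x$ gives $\int e^{q\psi_n}d\lambda\asymp e^{nT(q)}$.

For $W=W_i$ with $1\leq i<s$, and for $\rho>0$, define
$$L_k(y)=L_k^\rho(y)=\int_{W(\rho)}e^{\psi_k(y+w)}\,dw.$$

\begin{prop}\label{key}
Let $c=c_i$ and $\rho>0$.
\begin{enumerate}
\item For $q>1$ we have $\int L_k^q\,d\lambda\leq e^{kT_c(q)+o(k)}$.
\item We have $\inf_{y\in X}L_k(y)\geq e^{kp_c-o(k)}$.
\end{enumerate}
\end{prop}

We assume this proposition for the rest of the section. Fix $\rho_0$ such that $U(\rho_0)+S(\rho_0)$ projects onto $X$.

\begin{lemma}\label{decouple}
Let $F,G\geq0$. Suppose that $F(x+z)\asymp F(x)$ for $z\in A^{-n}U(\rho_0)$ and $G(x+z)\asymp G(x)$ for $z\in S(\rho_0)$. Then $\int F\cdot G\circ A^n\,d\lambda\asymp\int F\,d\lambda\int G\,d\lambda$.
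\end{lemma}
\begin{proof}
For every $y$ we have $\int_{U(\rho_0)}G(y+u)\,du\asymp\int G\,d\lambda$. In the integral on the left of the claim, replace $x$ by $x+A^{-n}u$ and average over $u\in U(\rho_0)$.
\end{proof}

Given a large $t$, put $n_0=0$, $n_i=[t/\chi_i]$ and $k_i=n_{i+1}-n_i=\ell_it+O(1)$. Between the times $n_i$ and $n_{i+1}$, the image of a ball of radius $e^{-t}$ is long in exactly the directions of $W_i$. Accordingly we define $G_s=1$ and
\begin{align*}
g_i(y)&=e^{\psi_{k_i}(y)}G_{i+1}(A^{k_i}y)&&(0\leq i<s),\\
G_i(y)&=\int_{W_i(\rho)}g_i(y+w)\,dw&&(1\leq i<s),
\end{align*}
and $G_0=g_0$. We show $\rho$ as a superscript when it changes. Lemma \ref{decouple} gives, for every real $q$,
\begin{equation}\label{gq}
\int g_i^q\,d\lambda\asymp e^{k_iT(q)}\int G_{i+1}^q\,d\lambda,\qquad
\int(G_0G_0^-)^q\,d\lambda\asymp\int G_0^q\,d\lambda\int(G_0^-)^q\,d\lambda.
\end{equation}

\begin{lemma}\label{balls}
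There is $C$ such that for all $x$ and all large $t$,
$$\mu(B(x,e^{-t}/C))\lesssim e^{-dt}G_0(x)G_0^-(x)\lesssim\mu(B(x,Ce^{-t})).$$
\end{lemma}
\begin{proof}
Let $u=\sum_{i=1}^sA^{-n_i}w_i$, where the $w_i$ are independent and uniform in $W_i(\rho)$. By bounded distortion, $G_0(x)\asymp\EE\,e^{\psi_{n_s}(x+u)}$. The $U_i$-component of $e^tu$ is the image of the $U_i$-component of $w_i$ under a similarity of ratio $\asymp1$, plus a term $o(1)$ depending on $w_{i+1},\dots,w_s$. Hence $e^tu$ is bounded, and it has a bounded density which is bounded below near $0$.

Define $u^-\in S$ in the same way, independently of $u$. The box $B=B_{n_s,n^-_{s^-}}$ is convex and symmetric, with diameter $\lesssim e^{-t}$. By \eqref{gibbs} and bounded distortion,
$$G_0(x)G_0^-(x)\asymp\EE\,\mu(x+u+u^-+B)/\vol(B).$$
The lemma follows from Fubini's theorem.
\end{proof}

For $w\in W_{i+1}(\rho)$ we have $G^\rho_{i+1}(y+w)\leq G^{2\rho}_{i+1}(y)$. We may restrict the integral defining $G_i$ to $A^{-k_i}W_i(\rho/2)$, or cover its domain by translates of that set. This gives, for $1\leq i<s$,
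\begin{equation}\label{sandwich}
e^{-c_ik_i}g_i^{\rho/2}(y)\lesssim G_i^\rho(y)\lesssim e^{-c_ik_i}\sum_{w\in\Gamma}g_i^{2\rho}(y+w),
\end{equation}
where $\Gamma$ does not depend on $y$ and has $\lesssim e^{c_ik_i}$ elements. Let $1\leq j\leq s$. Use the left inequality for $1\leq i<j$ and part 2 of Proposition \ref{key} for $i\geq j$. We obtain, uniformly in $x$,
\begin{equation}\label{lower}
\log G_0(x)\geq\psi_{n_j}(x)-t\sum_{i<j}\ell_ic_i+t\sum_{j\leq i<s}\ell_ip_{c_i}-o(t).
\end{equation}

\begin{lemma}\label{moments}
For all $q\in\R$ and $\rho>0$,
$$\log\int G_1^q\,d\lambda\leq t\sum_{1\leq i<s}\ell_iT_{c_i}(q)+o(t),$$
with equality if $q\notin(0,1)$.
\end{lemma}
\begin{proof}
By \eqref{gq}, $\int G_i\,d\lambda\asymp1$ for all $i$. This settles $q=1$.

Let $q>1$. By H\"older's inequality,
$$G_i(y)^q\leq L_{k_i}(y)^{q-1}\int_{W_i(\rho)}e^{\psi_{k_i}(y+w)}G_{i+1}(A^{k_i}y+A^{k_i}w)^q\,dw.$$
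Applying Lemma \ref{decouple} for each $w$ gives $\int G_i^q\lesssim\int L_{k_i}^q\int G_{i+1}^q$. Part 1 of Proposition \ref{key} now yields the upper bound. For the lower bound, use the left side of \eqref{sandwich} and \eqref{gq} for as long as $q_{c_i}\leq q$. At the first remaining index use $\int G_i^q\geq(\int G_i)^q\gtrsim1$. For the remaining indices $T_{c_i}(q)=0$.

Let $0<q<1$. We iterate fractional moments, as is usual for generalized random energy models. For $0<\theta\leq1$, the right side of \eqref{sandwich} and \eqref{gq} give
$$\|G_i^\rho\|_\theta\lesssim\exp\Big(k_i\frac{T(\theta)+(1-\theta)c_i}{\theta}\Big)\|G_{i+1}^{2\rho}\|_\theta.$$
At step $i$ take $\theta_i=\max\{q,\min\{1,q_{c_i}\}\}$. The fraction is then $T_{c_i}(q)/q$. Since $q\leq\theta_1\leq\theta_2\leq\cdots$ and $\|\cdot\|_\theta$ increases with $\theta$, these inequalities can be chained.

Let $q\leq0$. The upper bound follows from part 2 of Proposition \ref{key}. For the lower bound take $\theta\in(0,1)$ smaller than every $q_{c_i}$, $i\geq1$. Then use $\int G_1^q\geq\|G_1\|_\theta^q$ and the previous case.
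\end{proof}

\begin{proof}[Proof of Theorems \ref{lq} and \ref{formalism}]
Let $\tau$ be given by the formula in Theorem \ref{lq}. We have
$$r^{-d}\int\mu(B(x,r))^q\,d\lambda\lesssim\Sigma_r(q)\lesssim r^{-d}\int\mu(B(x,r'))^q\,d\lambda,$$
where $r'=2r$ for $q\geq0$ and $r'=r/2$ for $q<0$. The left inequality comes from averaging over the translates of one packing. So Lemmas \ref{balls} and \ref{moments} and \eqref{gq} give
\begin{equation}\label{sigma}
\Sigma_r(q)\leq r^{\tau(q)-o(1)}\qquad(q\in\R),
\end{equation}
and they prove Theorem \ref{lq} for $q\notin(0,1)$.

By Markov's inequality and the Borel--Cantelli lemma, the lower local dimension of $\mu$ is almost everywhere at least $\tau(q)/(q-1)$ for each $q>1$. Letting $q\downarrow1$ in \eqref{renyi} shows that it is at least $d-K(I_1)$. This applies to every Gibbs measure, and is trivial for $\lambda$. Therefore
\begin{equation}\label{dimmu}
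\mu_q(Z)>0\quad\Longrightarrow\quad\dimH Z\geq d-K(I_q).
\end{equation}

Now take $q$ and $\alpha$ as in Theorem \ref{formalism}, so that
$$\alpha=d-\sum_{q_c\leq q}\ell(a_q-c)-\sum_{q_c>q}\ell p_c.$$
If $q_c\leq q$, then $I_q\geq c$. This is clear when $q_c\leq1$, and otherwise $I_q\geq a_q\geq T(q)/(q-1)\geq c$. Together with the hypothesis this gives
$$q\alpha-\tau(q)=d-\sum_{q_c\leq q}\ell(I_q-c)=d-K(I_q).$$
Apply \eqref{lower} to $A$ and to $A^{-1}$, with $j$ the number of indices $i$ such that $q_{c_i}\leq q$. By the ergodic theorem and Lemma \ref{balls}, the upper local dimension of $\mu$ is at most $\alpha$ at $\mu_q$-almost every point.

We claim that, for $\eps>0$, the set where the lower local dimension is less than $\alpha-\eps$ is $\mu_q$-null. If $q>0$, then \eqref{sigma} and the Vitali covering lemma show that this set is empty or has Hausdorff dimension at most $q(\alpha-\eps)-\tau(q)$. So \eqref{dimmu} applies.

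If $q\leq0$, write $G_0G_0^-=e^{\Psi_t}G$ with $\Psi_t=\psi_{n_1}+\psi^-_{n_1^-}$, and put $p=\sum_{c>0}\ell p_c$. For small $\theta>0$, Lemmas \ref{decouple} and \ref{moments} give
$$\int e^{q\Psi_t}G^\theta\,d\lambda\leq e^{t(\ell_*T(q)+\theta p)+o(t)}.$$
Let $r=e^{-t}/2C$, with $C$ from Lemma \ref{balls}. Consider the points $x$ with $|\Psi_t(x)-\ell_*a_qt|\leq\eta t$ and $\mu(B(x,r))\geq r^{\alpha-\eps}$. Within distance $r$ of such a point, $\Psi_t$ changes by $O(1)$ and $G\gtrsim e^{t(p+\eps-\eta)}$. If $\eta$ is small and $t$ is large, Markov's inequality bounds the measure of the $r$-neighbourhood of these points by $e^{-t(\ell_*I_q+\theta\eps/2)}$. The points which occur for infinitely many integers $t$ thus form a set of dimension at most $d-\ell_*I_q-\theta\eps/2$. Here $K(I_q)=\ell_*I_q$, so \eqref{dimmu} and the ergodic theorem prove the claim.

We have shown that $\mu_q(X_\alpha)=1$, and \eqref{dimmu} gives the lower bound in Theorem \ref{formalism}. Let $Z$ be the set of points with $r^{\alpha+\eps}\leq\mu(B(x,r))\leq r^{\alpha-\eps}$ for all $r<r_0$. By \eqref{sigma} its upper box dimension is at most $q\alpha-\tau(q)+|q|\eps$. This gives the upper bound for $\dimP X_\alpha$.

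Finally let $0<q<1$, so that Theorem \ref{formalism} applies. For small $r_0$ we have $\mu_q(Z)>0$, and hence the lower box dimension of $Z$ is at least $q\alpha-\tau(q)$. Packing $Z$ gives $\Sigma_r(q)\geq r^{\tau(q)+2\eps}$ for all small $r$. This completes the proof of Theorem \ref{lq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{full}]
For each positive $c$ we now have $p_c=0$ and $T_c\equiv0$. Bounded distortion gives $\sup L_k^q\lesssim e^{h_Ak}\int L_k^q\,d\lambda$. As $q$ is arbitrary, Proposition \ref{key} shows that $L_k=e^{o(k)}$ uniformly. Hence $G_1=e^{o(t)}$ uniformly, and Lemma \ref{balls} gives \eqref{pointwise}. The statement about empty level sets follows.

For $1\leq i\leq s$ put $f_i(a)=\sum_{j<i}\ell_j(T^*(a)-c_j)$. These functions are convex, and their maximum is $K^+\circ T^*$. Given $\eps>0$ there is $\eta>0$ with the following property. For each $\rho$, all large $t$ and all $a\in[a_{\min},a_{\max}]$, the set
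\begin{equation}\label{cover}
\{u\in U(\rho):|\psi_{n_i}(u)/n_i-a|\leq\eta\}
\end{equation}
can be covered by $e^{t(\dim U-f_i(a)+\eps)}$ balls of radius $e^{-t}$.

To see this, use $\int_{U(\rho+1)}e^{q\psi_n}\lesssim e^{nT(q)}$ and Markov's inequality, for $q$ in a large bounded interval. They show that \eqref{cover} is covered by translates of $A^{-n_i}U(1)$ of total volume at most $e^{-n_iT^*(a)+\eps t/2}$. Passing to $e^{-t}$-neighbourhoods multiplies each volume by $\lesssim\exp(t\sum_{j<i}\ell_jc_j)$.

Let $Z^+(a)=\{u\in U:\psi_n(u)/n\to a\}$, and define $Z^-(a)\subset S$ likewise. The covering gives
$$\dimP Z^+(a)\leq\dim U-K^+(T^*(a)),$$
and similarly for $Z^-$. For $a=a_q$, the projection of $Z^+(a)+Z^-(a)$ to $X$ has full $\mu_q$-measure. In the expanding case this, \eqref{dimmu} and \eqref{pointwise} prove part 1.

In the invertible case we use the product inequalities \cite[Chapter 8]{mattila}
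$$\dimH Z^++\dimH Z^-\leq\dimH(Z^+\times Z^-)\leq\dimH Z^++\dimP Z^-.$$
The right one and \eqref{dimmu} give $\dimH Z^+(a)\geq\dim U-K^+(T^*(a))$ for $a\in(a_{\min},a_{\max})$. The same holds for $Z^-$. Since $T^*$ has infinite slope at both endpoints, the minimum in part 2 is attained at interior points $a,a^-$. By \eqref{pointwise}, $Z^+(a)+Z^-(a^-)$ projects into $X_\alpha$. The left inequality now gives the lower bound.

For the upper bound we average over scales, in the manner of \cite{mcmullen,king}. Call the minimum $M$. Let $u+v\in X_\alpha$ with $u\in U(\rho_0)$ and $v\in S(\rho_0)$. Let $a(t)$ be the point of $[a_{\min},a_{\max}]$ nearest to $\psi_{n_1}(u)/n_1$, and define $a^-(t)$ from $v$. Along some sequence $t_l\to\infty$, the means of these functions over $[1,t_l]$ with respect to $dt/t$ converge to limits $a$ and $a^-$. By \eqref{pointwise}, $\ell_0a+\ell_0^-a^-=d-\alpha$. So there are $i,j$ with $f_i(a)+f_j^-(a^-)\geq M$. The limits of the means do not change when $t$ is multiplied by a constant, and convexity gives
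$$\limsup_{t\to\infty}\Big(f_i\big(a(t\chi_1/\chi_i)\big)+f_j^-\big(a^-(t\chi_1^-/\chi_j^-)\big)\Big)\geq M.$$
Here $t$ may be restricted to integers, and $a(t\chi_1/\chi_i)=\psi_{n_i}(u)/n_i+o(1)$. Thus, for infinitely many integers $t$, the point $(u,v)$ lies in one of a fixed finite list of products of sets \eqref{cover}, each covered by $e^{t(d-M+4\eps)}$ balls of radius $e^{-t}$. Hence $\dimH X_\alpha\leq d-M+4\eps$.
\end{proof}

\section{Symbolic coding and entropy along leaves}\label{coding}

From now on $W=W_i$ and $c=c_i$, and $V$ is the sum of the remaining $U_j$. In this section and in Lemmas \ref{test} and \ref{ldp} we also allow $i=s$, in which case $V=\{0\}$.

Let $\nu$ be an invariant probability measure. Its natural extension gives a stationary process $(x_j)_{j\in\Z}$ in $[0,1)^d$, where $x_0$ has law $\nu$ and the digits $b_j=Ax_j-x_{j+1}$ lie in a finite subset of $\Z^d$. By hyperbolicity the digits determine the process, so they have entropy $h=h(\nu)$. The digits $b_l$ with $l<j$ determine $x_j^S$.

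Let $D_k=(b_0,\dots,b_{k-1})$. Let $Y_k$ be the cube of a fixed unit grid in $V$ which contains $A^kx_0^V$. Both are functions of $x_0$. The word $D_k$ determines the integer vector $A^kx_0-x_k$. It therefore confines $x_0$ to a translate of $CB_k$ and leaves $O(1)$ choices for $Y_k$.

Let $\F_j$ be generated by $x_j^V$ and the $b_l$ with $l<j$. Then $\F_{j+1}$ is generated by $\F_j$ and $b_j$. Put
$$\delta=\delta(\nu)=H(b_0\mid\F_0),\qquad I(\nu)=h_A-h(\nu).$$
The number $\delta$ plays the role of the partial entropy of Ledrappier and Young \cite{LY}. We write $\PP(D_k\mid Y_k)$ for the conditional probability of the value which actually occurs, and similarly for other variables.

\begin{lemma}\label{aep}
We have $H(D_k\mid Y_k)=k\delta+o(k)$. If $\nu$ is ergodic and $\sigma(Y_k)\subset\G_k\subset\F_0$, then in probability
$$-\tfrac1k\log\PP(D_k\mid\G_k)\to\delta,\qquad-\tfrac1k\log\PP(Y_k)\to h-\delta.$$
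\end{lemma}
\begin{proof}
The chain rule gives $H(D_k\mid Y_k)\geq H(D_k\mid\F_0)=k\delta$. For the converse fix $L$. Let $Z_j$ consist of $b_{j-M},\dots,b_{j-1}$ and the dyadic cube of side $2^{-M}$ containing $x_j^V$. By martingale convergence, $H(D_L\mid Z_0)\leq L\delta+1$ for large $M$. If $j$ and $k-j$ are large in terms of $M$, then $(D_j,Y_k)$ leaves at most $2^d$ choices for $Z_j$. The chain rule in blocks of length $L$ gives $\limsup H(D_k\mid Y_k)/k\leq\delta+O(1/L)$.

In the ergodic case $-\frac1k\log\PP(D_k\mid\F_0)=-\frac1k\sum_{j<k}\log\PP(b_j\mid\F_j)\to\delta$ almost surely. The ratio $\PP(D_k\mid\G_k)/\PP(D_k\mid\F_0)$ has mean at most $1$, and its logarithm has mean $o(k)$. So the logarithm is $o(k)$ in $L^1$, which proves the first limit. The second follows from the Shannon--McMillan--Breiman theorem and the identity $\PP(Y_k)=\PP(D_k)\PP(Y_k\mid D_k)/\PP(D_k\mid Y_k)$.
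\end{proof}

\begin{prop}\label{entropy}
If $\nu$ is ergodic, then $\delta(\nu)=\max\{c-I(\nu),0\}$.
\end{prop}

For expanding $A$ and $\dim V=1$ this is essentially a case of the theorem of Jordan and Rapaport \cite{JRap}, which rests on \cite{shmerkin}. We need it for all $V$, and give a direct proof. The plan is Hochman's \cite{hochman}: entropy in the fibres produces a convolution, and the convolution must smooth the projected measure. The smoothing comes from the next lemma, which is related to the flattening results of \cite{LMP,RS,khalil}. We regard $\xi\in\Z^d$ as a linear functional.

\begin{lemma}\label{flat}
Let $\nu$ be ergodic with $\delta>0$. There is $\kappa\in(0,\chi_s]$ with the following property. For each $\gamma>0$ there are $m\in\mathbb N$ and events $\Omega_n'$ such that, for large $n$, we have $\PP(\Omega'_n)\geq9/10$ and almost surely
$$\sum_{\xi\in\Z^d,\ |\xi|\leq e^{\kappa n}}\Big|\EE\big(1_{\Omega_n'}e^{2\pi i\xi(A^nx_0^W)}\mid\F_0\big)\Big|^{2m}\leq e^{\gamma n}.$$
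\end{lemma}
\begin{proof}
Let $E_j\subset W$ be the range of the conditional covariance of $x_j^W$ given $\F_j$. Since $x^W_{j+1}=Ax_j^W-b_j^W$, we have $E_{j+1}\subset AE_j$. By stationarity equality holds almost surely, and by ergodicity $d'=\dim E_j$ is constant. If $d'=0$, then $x_0$ is $\F_0$-measurable and $\delta=0$. So $d'>0$.

\emph{Separation of frequencies.} Choose eigenvectors $v_1,\dots,v_d$ of $A$ which are Galois conjugate and have algebraic integer entries. For $\xi\neq0$ the product of the $\xi(v_l)$ is a non-zero integer, so $|\xi(v_l)|\gtrsim|\xi|^{-d}$ for each $l$. For any $u\in W\setminus\{0\}$ we have
$$\frac{A^ju}{|A^ju|}=\sum_lu_l\omega_l^jv_l+o(1)\qquad(j\to\infty).$$
Here the sum is over the eigenvalues of one modulus, the $\omega_l$ are these eigenvalues divided by their modulus, and $\max|u_l|\asymp1$.

The sequence $(\omega_l^j)_l$ equidistributes in a compact group, which is a finite union of translates of a torus. No ratio $\omega_l/\omega_{l'}$ with $l\neq l'$ is a root of unity, so the coordinates are distinct characters of this torus. On each component, $z\mapsto\sum_lu_l\xi(v_l)z_l$ is therefore a trigonometric polynomial of bounded degree with a coefficient of size $\gtrsim|\xi|^{-d}$. By the Remez inequality, its modulus is at most $2\eta$ on a set of measure $\lesssim(\eta|\xi|^d)^\vartheta$. The exponent $\vartheta>0$ and the constant depend only on $A$. This bounds the upper density of those $j$ with $|\xi(A^ju)|\leq\eta|A^ju|$. Taking $u\in E_0$ and using the ergodic theorem, we get
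$$\PP\big(\|\xi|_{E_n}\|\leq\eta\big)=\PP\big(\|\xi|_{E_0}\|\leq\eta\big)\lesssim(\eta|\xi|^d)^\vartheta.$$
Put $\eta=e^{-\chi_sn}$ and sum over $0<|\xi|\leq2e^{\kappa n}$. If $\kappa$ is small, the following $\F_0$-measurable event has probability tending to $1$:
\begin{equation}\label{sep}
\text{the functionals $\xi\circ A^n|_{E_0}$ with $|\xi|\leq e^{\kappa n}$ are $1$-separated.}
\end{equation}

\emph{Sums of independent copies.} Let $\eps>0$ be small. Call $j$ \emph{good} if the conditional covariance of $x_j^W$ given $\F_j$ is at least $\sigma$ on $E_j$. We choose $\sigma>0$ so that this fails with probability at most $\eps/20$. Let $L$ be large, $m=\lceil e^{2\chi_1L}\rceil$ and $n'=L\lceil2n/L\rceil$. We call $0,L,\dots,n'-L$ the block times. Let $\Omega'_n$ be the event that \eqref{sep} holds and a proportion at least $1-\eps$ of the block times are good. By Markov's inequality, $\PP(\Omega_n')\geq9/10$ for large $n$.

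Condition on $\F_0$ and take $m$ independent copies of the process. Let $Z$ be the sum of the copies of $x_0^W$. Let $\G_j$ be generated by the copies of $D_j$, and put $Z_j=\EE(Z\mid\G_j)$. Fix $z\in W$, and for a block time $j$ let
$$N_j=|A^j(z-Z_j)|/\sqrt m,\qquad\Theta=A^j(Z_{j+L}-Z_j).$$
Given $\G_j$, the vector $\Theta$ is a sum of $m$ independent, centred, uniformly bounded vectors in $E_j$. They are the copies of $\EE(x_j^W\mid\F_{j+L})-\EE(x_j^W\mid\F_j)$. Hoeffding's inequality gives
\begin{equation}\label{hoeff}
\EE\big(e^{|\Theta|/(\eps\sqrt m)}\mid\G_j\big)\leq C_\eps.
\end{equation}

Suppose that $j$ is good for at least half of the copies. Since $\F_{j+L}$ determines $x_j^W$ up to $O(e^{-\chi_sL})$, the corresponding summands have covariance at least $\sigma/2$ on $E_j$. Hence the characteristic function of $\Theta$ is bounded by $e^{-m\sigma|\eta|^2/16}$ for $\eta$ in a ball whose radius depends on $\sigma$. Esseen's inequality \cite{esseen} bounds the mass of any unit ball by a constant times the integral of the modulus of the characteristic function over that ball. So $\Theta$ lies in any given unit ball with probability at most $C_\sigma m^{-d'/2}$.

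Let $J_j\in[1,e^{cL}]$ be the Jacobian of $A^L|_{E_j}$. For $R\geq1$, the event $N_{j+L}\leq R$ confines $\Theta$ to a translate of $\{w\in E_j:|A^Lw|\leq2R\sqrt m\}$. By the choice of $m$, this set is covered by $\lesssim R^{d'}m^{d'/2}/J_j$ unit balls. Therefore
\begin{equation}\label{anti}
\EE\big(e^{-N_{j+L}/2}\mid\G_j\big)\leq C'_\sigma/J_j.
\end{equation}

At every block time $N_{j+L}\geq2(N_j-|\Theta|/\sqrt m)$, because $e^{\chi_sL}\geq2$. Thus
$$e^{-N_{j+L}}\leq e^{-N_j}\,e^{|\Theta|/\sqrt m}\,e^{-N_{j+L}/2}.$$
Put $J_j'=J_j^{1-\eps}$ if $j$ is good for at least half of the copies, and $J'_j=1$ otherwise. H\"older's inequality, \eqref{hoeff} and \eqref{anti} give
$$\EE\big(e^{-N_{j+L}}\mid\G_j\big)\leq C_1e^{-N_j}/J_j'.$$
The constant $C_1$ depends on $\eps$ and $\sigma$, but not on $L$ or $m$. As $J_j'$ is $\G_j$-measurable, iteration gives $\EE(e^{-N_{n'}}\prod_jJ_j')\leq C_1^{n'/L}$.

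Let $\mathcal J=\prod_jJ_j$ be the Jacobian of $A^{n'}|_{E_0}$. If all the copies lie in $\Omega_n'$, then the second case in the definition of $J_j'$ occurs for a proportion at most $2\eps$ of the block times. So $\prod_jJ_j'\geq\mathcal Je^{-3\eps cn'}$. Also $|A^{n'}(Z-Z_{n'})|\lesssim m$. Hence
$$\PP\big(\text{all copies lie in }\Omega_n',\ |A^{n'}(Z-z)|\leq1\mid\F_0\big)\leq C_mC_1^{n'/L}e^{3\eps cn'}/\mathcal J.$$
Choosing first $\eps$ and then $L$, we make this at most $e^{\gamma n/2}/\mathcal J$ for all large $n$.

\emph{Conclusion.} Restrict the law of $Z$ to the event that all copies lie in $\Omega_n'$, and convolve it with the uniform distribution on $\{w\in E_0:|A^{n'}w|\leq1/10\}$. The result has a density $f$ on a translate of $E_0$. Its support has diameter $\lesssim m$, and $\|f\|_2^2\leq\|f\|_\infty\lesssim e^{\gamma n/2}$. If $|\xi|\leq e^{\kappa n}$, then $|\xi(A^nw)|\leq1/10$ on the small ellipsoid above. So the term indexed by $\xi$ in the lemma is at most $4|\hat f(\xi\circ A^n)|^2$. If \eqref{sep} fails, all terms vanish. If it holds, Bessel's inequality for separated frequencies bounds their sum by $C_m'\|f\|_2^2$.
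\end{proof}

\begin{proof}[Proof of Proposition \ref{entropy}]
The variable $Y_k$ takes $\lesssim e^{k(h_A-c)}$ values. By Lemma \ref{aep},
$$\Delta=(h_A-c)-(h-\delta)=I(\nu)-c+\delta\geq0.$$
We must show that $\delta$ and $\Delta$ are not both positive. Suppose that they are. Apply Lemma \ref{flat} with $\gamma=\kappa\Delta/8\chi_1$, and let $N=[\kappa n/2\chi_1]$, so that $N\Delta=4\gamma n+O(1)$. Let $\hat Y=(Y_n,Y_{n+N})$. Let $Y'$ be the grid cube containing $A^Nx_n^V$, which has the same law as $Y_N$.

By Lemma \ref{aep} and Markov's inequality there are events $\Omega_n$, of probability at least $1/2$ for large $n$, on which
\begin{gather}
\PP(Y')\geq e^{-N(h-\delta)-o(n)},\qquad\PP(\hat Y\mid Y_n)\leq e^{-N(h-\delta)+o(n)},\label{t1}\\
\PP(D_n\mid\hat Y)\leq e^{o(n)}\PP(D_n\mid Y_n),\qquad\PP(\Omega_n'\mid Y_n,D_n)\geq1/2.\label{t2}
\end{gather}
The error terms here are deterministic. Call a value of $(\hat Y,D_n)$ \emph{admissible} if it is taken on $\Omega_n$.

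Take two copies $x,\tilde x$ of the process which share $Y_n$ and are conditionally independent given $Y_n$. Let $\mathcal A$ be the event that $(\hat Y(x),D_n(\tilde x))$ is admissible and $\tilde x\in\Omega_n'$. Summing over admissible values and using \eqref{t2}, we find
\begin{equation}\label{big}
\PP(\mathcal A)\geq\tfrac12\sum\PP(\hat Y)\PP(D_n\mid Y_n)\geq e^{-o(n)}\sum\PP(\hat Y,D_n)\geq e^{-o(n)}.
\end{equation}

Put
$$v=A^n(x_0-x_0^W),\qquad z=A^n\tilde x_0^W,\qquad\mathcal B=\{u:|A^Nu^V|,|u^W|,|u^S|\leq1\}.$$
On $\mathcal A$ there is $x'\in\Omega_n$ with $\hat Y(x')=\hat Y(x)$ and $D_n(x')=D_n(\tilde x)$. The components of $v+z-A^nx_0'$ in $V$, $W$ and $S$ are
$$A^n(x_0-x_0')^V,\qquad(\tilde x_n-x_n')^W,\qquad A^n(x_0-x_0')^S.$$
So $v+z\in x_n'+C\mathcal B$ modulo $\Z^d$. By \eqref{t1}, $Y'$ takes at most $e^{N(h-\delta)+o(n)}$ values on $\Omega_n$. Moreover $\vol\mathcal B\asymp e^{-N(h_A-c)}$. Hence there is a fixed set $Q\subset X$ with $\lambda(Q)\leq e^{-N\Delta+o(n)}$ such that $v+z+2\mathcal B\subset Q$ on $\mathcal A$.

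Condition on the $\sigma$-algebra $\F_0$ of $\tilde x$, which determines $Y_n$. Let $\zeta_1$ be the law of $v$ on $X$, restricted to the event that the second inequality in \eqref{t1} holds for $x$. Let $\zeta_2$ be the law of $z$ on $X$, restricted to $\Omega'_n$. Given $Y_n$, the vector $v$ ranges over a subset of $\R^d$ of bounded diameter. So any translate of $\mathcal B$ in $X$ allows only $O(1)$ values of $Y_{n+N}$, and has $\zeta_1$-measure at most $e^{-N(h-\delta)+o(n)}$.

Let $f$ be the convolution of $\zeta_1$, the uniform distribution on $\mathcal B$, and the Fej\'er kernel of degree $\lceil e^{\chi_1N}\rceil$ in each variable. Then $\|f\|_1\leq1$ and $\|f\|_\infty\leq e^{N\Delta+o(n)}$, and $\hat f$ is supported in $|\xi|\leq e^{\kappa n}$. The Fej\'er kernel gives mass $\gtrsim1$ to $\mathcal B$. The conditional probability of $\mathcal A$ is therefore
$$\lesssim\int_Qf*\zeta_2\,d\lambda\leq\sum_\xi|\hat f(\xi)|\,|\hat\zeta_2(\xi)|\,|\hat1_Q(\xi)|.$$
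By Lemma \ref{flat}, at most $e^{2\gamma n}$ of the relevant frequencies have $|\hat\zeta_2(\xi)|\geq e^{-\gamma n/2m}$. Each of them contributes at most $\lambda(Q)\leq e^{-4\gamma n+o(n)}$. The others contribute in total at most
$$e^{-\gamma n/2m}\|f\|_2\lambda(Q)^{1/2}\leq e^{-\gamma n/2m+o(n)}.$$
Thus $\PP(\mathcal A)$ is exponentially small, contradicting \eqref{big}.
\end{proof}

\section{Upper bound}\label{ub}

For an invariant measure $\nu$ put $J(\nu)=c-\delta(\nu)$. Invariant events are measurable with respect to the past digits, up to null sets. So $\delta(\nu)$ is the mean of $\delta$ over the ergodic components of $\nu$. By Proposition \ref{entropy}, $J(\nu)$ is the mean of $\min\{I,c\}$ over these components. When $W=U$ we have $J=I$.

The next two lemmas give a large deviation bound on all leaves, with rate $J$. They are close in spirit to the variational principle for unstable pressure \cite{HWZ}.

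\begin{lemma}\label{test}
For each invariant $\nu$ there are lower semicontinuous functions $F_k:X\to[0,ck]$ such that $\int F_k\,d\nu\geq kJ(\nu)-o(k)$ and, for all $y$, $k$ and $\rho$,
$$\int_{W(\rho)}\exp\Big(\sup_{z\in\rho B_k}F_k(y+w+z)\Big)\,dw\leq C_\rho.$$
\end{lemma}
\begin{proof}
Regard $\PP(D_k\mid Y_k)$ as a function on $X$, equal to zero where the value of $Y_k$ has probability zero. Let $F_k(x)$ be the supremum of $\log^+(e^{ck}\PP(D_k\mid Y_k))$ over the open set $x+B_k$. Then $F_k$ is lower semicontinuous and $\int F_k\,d\nu\geq ck-H(D_k\mid Y_k)$, so Lemma \ref{aep} gives the first claim.

On $y+W(\rho)+(\rho+1)B_k$ the variable $Y_k$ takes $O_\rho(1)$ values. For a given word, the $w\in W(\rho)$ such that $D_k$ takes this value somewhere on $y+w+(\rho+1)B_k$ form a set of measure $O_\rho(e^{-ck})$. For each value of $Y_k$, the conditional probabilities of the words sum to at most $1$. The second claim follows.
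\end{proof}

Let $\Q_n$ be the partition of $W$ into products of dyadic cubes, of side $2^{-[n\chi_j/\log2]}$ in $U_j$. These partitions are nested. If $Q\in\Q_n$ has centre $w_Q$, then
\begin{equation}\label{cells}
W(1/3)\subset A^n(\overline Q-w_Q)\subset W(d).
\end{equation}
We write $\mathcal E_k(x)$ for the empirical measure of $x,Ax,\dots,A^{k-1}x$.

\begin{lemma}\label{ldp}
For each invariant $\nu$ and $\eps>0$ there is a neighbourhood $\mathcal O$ of $\nu$ in the space of probability measures such that, for each $\rho$ and all large $k$,
$$\sup_y\vol\{w\in W(\rho):\mathcal E_k(y+w)\in\mathcal O\}\leq e^{-k(J(\nu)-\eps)}.$$
\end{lemma}
\begin{proof}
Let $Q\in\Q_n$. By Lemma \ref{test} and \eqref{cells}, the mean of $\exp\sup_{w\in Q'}F_m(A^n(y+w))$ over the cells $Q'\in\Q_{n+m}$ inside $Q$ is at most a constant $C_2$ independent of $m$. Iterate this along $n=j,j+m,j+2m,\dots$, and then apply H\"older's inequality over $0\leq j<m$. We obtain
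$$\int_{W(\rho)}\exp\Big(\frac1m\sum_{n<k}F_m(A^n(y+w))\Big)\,dw\lesssim C_2^{k/m+1}.$$
Choose $m$ with $\log C_2<m\eps/4$ and $\int F_m\,d\nu>m(J(\nu)-\eps/2)$. Let $\mathcal O$ consist of the probability measures which satisfy the latter inequality. It is open by lower semicontinuity, and Markov's inequality finishes the proof.
\end{proof}

\subsection*{Proof of part 1 of Proposition \ref{key}}
For $q>1$ we have $T_c(q)=\max\{0,T(q)-(q-1)c\}$. Every invariant $\nu$ satisfies
\begin{equation}\label{vp}
q\int\psi\,d\nu-I(\nu)-(q-1)J(\nu)\leq T_c(q).
\end{equation}
It is enough to check this for ergodic $\nu$. By the variational principle, the left side is at most $qT(1)=0$ if $J=I$, and at most $T(q)-(q-1)c$ if $J=c$.

Cover the invariant measures by finitely many neighbourhoods $\mathcal O_l$ of invariant measures $\nu_l$. We choose them so that Lemma \ref{ldp} holds for both $W$ and $U$, and so that the integral of $\psi$ varies by at most $\eps$ on each. For large $k$ every $\mathcal E_k(x)$ lies in some $\mathcal O_l$. Let $L_{k,l}(y)$ be the part of $L_k(y)$ coming from those $w$ with $\mathcal E_k(y+w)\in\mathcal O_l$. Lemma \ref{ldp} for $W$ gives
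$$\sup L_{k,l}\leq\exp k\Big(\int\psi\,d\nu_l-J(\nu_l)+2\eps\Big).$$
The same lemma for $U$, with Fubini's theorem, gives
$$\int L_{k,l}\,d\lambda\lesssim\exp k\Big(\int\psi\,d\nu_l-I(\nu_l)+2\eps\Big).$$
By \eqref{vp}, $\int L_{k,l}^q\,d\lambda\lesssim e^{k(T_c(q)+2q\eps)}$. Since $L_k\leq\sum_lL_{k,l}$, the result follows.\qed

\section{Lower bound}\label{lb}

We first prove the bound outside an exponentially small set of leaves, and then remove the exceptions.

We use the concentration inequality of \cite[Section 2]{CG}. Consider a Gibbs measure on a mixing subshift of finite type, one-sided or two-sided. Take a function of $k$ consecutive points of an orbit which is $1$-Lipschitz in each variable. It differs from its mean by more than $u$ with probability at most $2e^{-u^2/Ck}$, where $C$ does not depend on $k$. Through a Markov partition, with a suitable symbolic metric, the same holds for $(X,A,\lambda)$ and functions with a fixed H\"older modulus in each variable.

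\begin{lemma}\label{most}
For $p<p_c$ and $\rho>0$ there is $\gamma>0$ such that $\lambda\{L_k^\rho\leq e^{kp}\}\leq e^{-\gamma k}$ for all large $k$.
\end{lemma}
\begin{proof}
As $\theta$ increases to $\min\{1,q_c\}$ we have $I_\theta<c$ and $a_\theta-I_\theta\to p_c$. Fix such a $\theta$, and $\eps>0$, with $a_\theta-I_\theta-4\eps>p$. Let $\tilde\psi=\theta\psi-T(\theta)$ and
$$M(y)=\int_{W(\rho)}\big(e^{\tilde\psi_k}1_{\{\psi_k\geq k(a_\theta-\eps)\}}\big)(y+w)\,dw.$$
The Gibbs property and the ergodic theorem for $\mu_\theta$ give $\int M\,d\lambda\gtrsim1$. Since $I_\theta<c$, part 1 of Proposition \ref{key}, applied to $\tilde\psi$, gives $\int M^q\,d\lambda\leq e^{o(k)}$ for some $q>1$. By H\"older's inequality, $M\gtrsim1$ on a set of measure $e^{-o(k)}$. On that set
$$L_k\gtrsim e^{k((1-\theta)(a_\theta-\eps)+T(\theta))}\geq e^{k(a_\theta-I_\theta-\eps)}.$$

Now $\log L_k(y)$ is the value at $(y,Ay,\dots,A^{k-1}y)$ of the function
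$$(y_0,\dots,y_{k-1})\mapsto\log\int_{W(\rho)}\exp\sum_{j<k}\psi(y_j+A^jw)\,dw.$$
In each variable this has the same modulus of continuity as $\psi$. So $\log L_k$ is within $\eps k$ of its mean outside an exponentially small set. The set found above is not exponentially small, and hence the mean is at least $k(a_\theta-I_\theta-3\eps)$ for large $k$. A second use of concentration proves the lemma.
\end{proof}

Fix $p<p_c$ and a large integer $k_0$. For $M\geq k_0$ define the compact sets
$$Z_M=\{y:L_k^{1/3}(y)\leq e^{kp}\text{ for all }k_0\leq k\leq M\}+W(d),\qquad Z=\bigcap_MZ_M.$$

\begin{lemma}\label{null}
If $\nu$ is ergodic and $\delta(\nu)>0$, then $\nu(Z)=0$.
\end{lemma}
\begin{proof}
If $L_k^{1/3}(y)\leq e^{kp}$, then $L_k^{1/6}\lesssim e^{kp}$ on $y+W(1/6)+B_k$. This set has measure $\asymp e^{-k(h_A-c)}$. Take a maximal disjoint family of such sets, and apply Lemma \ref{most} with a slightly larger $p$. It follows that $Z$ is covered by $\lesssim e^{k(h_A-c-\gamma)}$ translates of $W(d+1)+2B_k$. So $Y_k$ takes $\lesssim e^{k(h_A-c-\gamma)}$ values on $Z$. But $h-\delta=h_A-c$ by Proposition \ref{entropy}. By Lemma \ref{aep}, the probability of any set of so few values tends to $0$.
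\end{proof}

\subsection*{Proof of part 2 of Proposition \ref{key}}
We descend through the cells of a given leaf, collecting the required growth where it is available and moving at random elsewhere. Frequent random moves would create entropy along leaves, and Lemma \ref{null} will then give a contradiction.

Fix $Q_0\in\Q_0$. After applying a fixed power of $A$ and translating $y$, it is enough to bound $\int_{Q_0}e^{\psi_N(y+w)}dw$ from below, uniformly in $y$. Given $y$ and $M$, we define a random decreasing sequence of cells starting from $Q_0$. Suppose that we have reached $Q\in\Q_n$, and let $y_Q=A^n(y+w_Q)$.
\begin{enumerate}
\item If $L_k^{1/3}(y_Q)>e^{kp}$ for some $k\in[k_0,M]$, take the least such $k$. Choose $Q'\in\Q_{n+k}$ inside $Q$ with probability proportional to $\exp\psi_k(A^n(y+w_{Q'}))$.
\item Otherwise take $k=k_0$ and choose $Q'\in\Q_{n+k}$ inside $Q$ uniformly. We call this a \emph{blind step} starting at time $n$. As $k_0$ is large, each choice has probability at most $1/2$.
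\end{enumerate}
Let $w$ be the limit point of the cells. For each step consider
$$\frac{\vol Q'}{\vol Q}\cdot\frac{\exp\psi_k(A^n(y+w))}{\PP(Q'\mid Q)}.$$
For a step of the first kind this is at least $e^{kp-C}$, by bounded distortion and \eqref{cells}. Here $C$ does not depend on $k_0$ or $M$. For a blind step it is at least $e^{kp-k_0\|\psi\|_\infty}$, since $p<0$.

Let $\beta_N$ be the number of blind steps starting before time $N$. Multiply the quantities above over all steps starting before time $N$. The expectation of the product is at most $C_M\int_{Q_0}e^{\psi_N(y+w')}dw'$, because the cells at which the procedure can stop partition $Q_0$ and have depth at most $N+M$. By Jensen's inequality,
\begin{equation}\label{descent}
\log\int_{Q_0}e^{\psi_N(y+w')}\,dw'\geq N\Big(p-\frac C{k_0}\Big)-k_0\|\psi\|_\infty\,\EE\beta_N-O_M(1).
\end{equation}
We claim that, for fixed $p$ and $k_0$,
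\begin{equation}\label{rare}
\lim_{M\to\infty}\limsup_{N\to\infty}\sup_y\frac{\EE\beta_N}N=0.
\end{equation}
Given this, we let $N$, $M$ and $k_0$ tend to infinity in \eqref{descent}, in that order, and then let $p\uparrow p_c$. This proves the proposition.

Suppose that \eqref{rare} fails. Then there are $\eta>0$, sequences $M_l,N_l\to\infty$ and points $y_l$ with $\EE\beta_{N_l}\geq\eta N_l$. Passing to a subsequence, the measures $\EE\,\mathcal E_{N_l}(y_l+w)$ converge to an invariant measure $\nu$. Let $\nu_0$ be the part of $\nu$ made up of the ergodic components with $\delta=0$.

If $\nu_0\neq0$, apply Lemma \ref{test} to its normalization, for which $J=c$. Let $O$ be the open set $\{F_k>(c-\eta/4)k\}$. If $\nu_0=0$, let $O$ be empty. Since $F_k\leq ck$, we have $\nu_0(X\setminus O)\leq\eta/8$ for large $k$. By the integral bound in Lemma \ref{test}, each $Q\in\Q_n$ contains at most $Ce^{\eta k/4}$ cells $Q'\in\Q_{n+k}$ such that $A^n(y_l+\overline{Q'})$ meets $O$. We fix $k$ so large that also $2Ce^{\eta k/4}2^{-\eta k/2}\leq\eta/8$.

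The closed sets
$$Z_M'=\{x\notin O:A^jx\in Z_M\text{ for some }0\leq j<k\}$$
decrease as $M$ grows. By Lemma \ref{null}, their intersection has $\nu$-measure at most $\nu_0(X\setminus O)\leq\eta/8$. Weak convergence therefore gives
\begin{equation}\label{visits}
\limsup_{l\to\infty}\frac1{N_l}\sum_{n<N_l}\PP\big(A^n(y_l+w)\in Z'_{M_l}\big)\leq\eta/8.
\end{equation}

Let $\beta(n)$ count the blind steps starting in $[n,n+k)$. It is determined by the cell of $\Q_{n+k}$ through which the descent passes. If a blind step starts at time $n+j$, then $A^{n+j}(y_l+w)\in Z_{M_l}$ by \eqref{cells}. So $\beta(n)>0$ implies that $A^n(y_l+w)$ lies in $O$ or in $Z'_{M_l}$.

All the blind steps counted by $\beta(n)$, except possibly the last, end by time $n+k$. Hence, given the cell of $\Q_n$, each cell of $\Q_{n+k}$ with $\beta(n)>\eta k/2$ has probability at most $2^{1-\eta k/2}$. By the choice of $k$,
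$$\PP\big(\beta(n)>\eta k/2\text{ and }A^n(y_l+w)\in O\big)\leq\eta/8.$$
As $\beta(n)\leq k$, we conclude that
$$\frac{\EE\beta(n)}k\leq\frac\eta2+\frac\eta8+\PP\big(A^n(y_l+w)\in Z'_{M_l}\big).$$
Finally, $\sum_{n<N_l}\beta(n)\geq k(\beta_{N_l}-k)$. Averaging over $n<N_l$ and using \eqref{visits} gives $\eta\leq3\eta/4$. This contradiction proves \eqref{rare}.\qed

\begin{thebibliography}{99}
\bibitem{BF} J. Barral and D.-J. Feng, \emph{Multifractal formalism for almost all self-affine measures}, Comm. Math. Phys. 318 (2013).
\bibitem{BF2} J. Barral and D.-J. Feng, \emph{On multifractal formalism for self-similar measures with overlaps}, Math. Z. 298 (2021).
\bibitem{BM} J. Barral and M. Mensi, \emph{Gibbs measures on self-affine Sierpi\'nski carpets and their singularity spectrum}, Ergodic Theory Dynam. Systems 27 (2007).
\bibitem{BKK} A. Batsis, A. K\"aenm\"aki and T. Kempton, \emph{Local dimension spectrum for dominated planar self-affine sets}, arXiv:2401.13626.
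\bibitem{bowen} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.
\bibitem{CG} J.-R. Chazottes and S. Gou\"ezel, \emph{Optimal concentration inequalities for dynamical systems}, Comm. Math. Phys. 316 (2012).
\bibitem{esseen} C.-G. Esseen, \emph{On the concentration function of a sum of independent random variables}, Z. Wahrsch. Verw. Gebiete 9 (1968).
\bibitem{falconer} K. J. Falconer, \emph{Generalized dimensions of measures on self-affine sets}, Nonlinearity 12 (1999).
\bibitem{hochman} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).
\bibitem{HWZ} H. Hu, W. Wu and Y. Zhu, \emph{Unstable pressure and u-equilibrium states for partially hyperbolic diffeomorphisms}, Ergodic Theory Dynam. Systems 41 (2021).
\bibitem{JR} T. Jordan and M. Rams, \emph{Multifractal analysis for Bedford--McMullen carpets}, Math. Proc. Cambridge Philos. Soc. 150 (2011).
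\bibitem{JRap} T. Jordan and A. Rapaport, \emph{Dimension of ergodic measures projected onto self-similar sets with overlaps}, Proc. Lond. Math. Soc. 122 (2021).
\bibitem{khalil} O. Khalil, \emph{Exponential mixing via additive combinatorics}, arXiv:2305.00527.
\bibitem{king} J. F. King, \emph{The singularity spectrum for general Sierpi\'nski carpets}, Adv. Math. 116 (1995).
\bibitem{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms II}, Ann. of Math. 122 (1985).
\bibitem{LPZ} J. Li, W. Pan and Z. Zhang, \emph{Dimension of affine iterated function systems on $\R^d$}, arXiv:2610.15485.
\bibitem{LMP} E. Lindenstrauss, D. Meiri and Y. Peres, \emph{Entropy of convolutions on the circle}, Ann. of Math. 149 (1999).
\bibitem{mattila} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.
\bibitem{mcmullen} C. McMullen, \emph{The Hausdorff dimension of general Sierpi\'nski carpets}, Nagoya Math. J. 96 (1984).
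\bibitem{olsen} L. Olsen, \emph{Self-affine multifractal Sierpinski sponges in $\R^d$}, Pacific J. Math. 183 (1998).
\bibitem{pesin} Ya. Pesin, \emph{Dimension theory in dynamical systems}, University of Chicago Press, 1997.
\bibitem{PW} Ya. Pesin and H. Weiss, \emph{A multifractal analysis of equilibrium measures for conformal expanding maps and Moran-like geometric constructions}, J. Stat. Phys. 86 (1997).
\bibitem{PU} F. Przytycki and M. Urba\'nski, \emph{Conformal fractals: ergodic theory methods}, Cambridge University Press, 2010.
\bibitem{rapaport} A. Rapaport, \emph{The exact overlaps conjecture for diagonal self-affine sets}, arXiv:2612.02048.
\bibitem{RS} E. Rossi and P. Shmerkin, \emph{On measures that improve $L^q$ dimension under convolution}, Rev. Mat. Iberoam. 36 (2020).
\bibitem{shmerkin} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019).
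\end{thebibliography}
\end{document}
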